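\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\eps}{\epsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}
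\newcommand{\dv}{\mathrel{\mid^{*}}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\sloppy
\title[Zeros of elliptic $L$-functions]{On the distribution of zeros of elliptic $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G40, Secondary 11G05, 11M26}
\keywords{elliptic curve, zero-density estimate, analytic rank, GRH}

\begin{abstract}
We prove a zero-density theorem for the $L$-functions of the modular elliptic curves over an arbitrary number field, ordered by height. It saves a power in every half-plane $\Re s\geq\sigma>1/2$. Over a totally real field it follows unconditionally that, for almost all elliptic curves of height at most $X$, the non-trivial zeros with bounded ordinate lie within $o(1)$ of the critical line, and the analytic rank is $o(\log X)$. The main step is a mean square bound of Lindel\"of strength for partial sums of $1/L(s,E)$ whose length reaches the square root of the conductor.
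\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $K$ be a number field of degree $d$, and let $\cE(X)$ be the set of isomorphism classes of elliptic curves over $K$ of naive height at most $X$. It has $\asymp X^{5/6}$ members \cite{Den,Phi}. We normalize $L(s,E)$ to have central point $1/2$, and call $E$ \emph{modular} if $L(s,E)$ is automorphic. The bounds in the literature for the average analytic rank in this family assume the Generalized Riemann Hypothesis. We show that an approximate form of GRH holds for almost every modular curve.

\begin{theorem}\label{density}
There is a constant $C=C(K)$ with the following property. Let $\eps>0$, $\frac12\le\sigma\le1$ and $X,T\ge1$. With
\[
O_{K,\eps}\left(T^{C}X^{\frac56-\frac14\left(\sigma-\frac12\right)+\eps}\right)
\]
exceptions, every modular $E\in\cE(X)$ satisfies
\[
X^{-\eps}\le|L(s,E)|\le X^{\eps}\qquad\text{for all $s$ with }\Re s\ge\sigma,\ |\Im s|\le T.
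\]
In particular, $L(s,E)$ has no zero in this region.
\end{theorem}

Over a totally real field, such as $\bQ$, no hypothesis remains.

\begin{corollary}\label{cor}
Let $K$ be totally real. Fix $0<\delta\le\frac12$, $B\ge1$ and $W\in C_c^\infty(0,\infty)$. All but $O(X^{5/6-\delta/10})$ curves $E\in\cE(X)$ are modular and have the following properties.
\begin{enumerate}
\item Every non-trivial zero $\rho$ of $L(s,E)$ with $|\Im\rho|\le X^{\delta/(50C)}$ satisfies $|\Re\rho-\frac12|<\delta$.
\item Let $\nm\fp$ be the norm of the prime ideal $\fp$. For all $1\le x\le X^B$,
\[
\sum_{\fp}\frac{a_\fp(E)}{\nm\fp^{1/2}}\,W\Big(\frac{\nm\fp}{x}\Big)\log\nm\fp\ll x^{\frac12+\delta}\log X .
\]
\end{enumerate}
\end{corollary}

\begin{remark}
(1) Kowalski and Michel \cite{KM99} removed GRH from the bound for the analytic rank of $J_0(q)$ by proving a density theorem near the critical line. Young \cite{You} asked whether this can be imitated for elliptic curves. Baier and Zhao \cite{BZ} judged such a density theorem to be out of reach, because of the root numbers. Theorem \ref{density} gives one, up to the factor $X^\eps$. Its proof uses nothing about root numbers except that they have modulus one.

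(2) Density theorems for general automorphic families \cite{KM02,HT} apply to $\cE(X)$, but are non-trivial only when $\sigma$ is bounded away from $1/2$. Elliptic curves are too sparse among automorphic forms. There are about $X^2$ newforms of weight two and level at most $X$. Even the density hypothesis for these would allow $X^{4(1-\sigma)}$ exceptions, which is less than $X^{5/6}$ only for $\sigma>19/24$.

(3) Since the saving is a power of $X$, the conclusions hold for almost all curves in any subfamily of density $X^{-o(1)}$. The families with a fixed finite set of local conditions counted by Cho and Jeong \cite{CJ} are examples.

(4) Take $K=\bQ$, and assume Vojta's truncated height inequality, a proof of which has been announced. By Jeong, Oh and Park \cite[Proposition 3.2]{JOP}, only $O(X^{5/6+\eps}Y^{-1/6}+X^{1/2+\eps})$ curves of conductor less than $X$ have height greater than $XY$. Choosing $Y=X^{(\sigma-1/2)/4}$, we see that Theorem \ref{density} then holds for curves ordered by conductor, with $\frac1{24}$ in place of $\frac14$.
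\end{remark}

Our second result concerns the analytic rank $r_E=\ord_{s=1/2}L(s,E)$.

\begin{theorem}\label{rank}
For $\eps>0$, $X\ge1$ and $R\ge0$,
\[
\#\{E\in\cE(X)\text{ modular}: r_E\ge R\}\ll_{K,\eps}X^{\frac56+\eps}e^{-\pi R/4}.
\]
Consequently, the sum of $r_E$ over the modular $E\in\cE(X)$ is $o(X^{5/6}\log X)$.
\end{theorem}

Without GRH, the best bound for this average that we know of in the literature is the pointwise bound $r_E\ll\log X$ (see Mestre \cite{Mes}). Selmer groups and Iwasawa theory show that a majority of curves over $\bQ$ have $r_E\le1$ \cite{BS,BSZ}, but they do not limit the size of $r_E$ on the other curves.

Theorem \ref{rank} falls short of what GRH gives, since it says nothing for bounded $R$. Under GRH the average of $r_E$ is bounded, by Brumer \cite{Bru}, Heath-Brown \cite{HB04} and Young \cite{You}, and so is every moment \cite{HB04,CJ}. Phillips \cite{Phi} and Phillips and Sharma \cite{PS} treat number fields. For the quadratic twists of a single curve over $\bQ$, an unconditional evaluation of the mean analytic rank has been announced in \cite{OAIa}.

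Both theorems come from a mean value estimate, and we need a model for our curves in order to state it. Let $\cO$ be the ring of integers of $K$, and write $\nm{\cdot}$ for the absolute norm of an ideal or an element. At an infinite place $v$, let $|\cdot|_v$ be the usual modulus on $K_v$ and put $d_v=[K_v:\bR]$. For $a,b\in\cO$ with $\Delta=4a^3+27b^2\ne0$, the curve
\[
E_{a,b}:y^2=f(x),\qquad f(x)=x^3+ax+b,
\]
has naive height $\nm\fu^{-12}\prod_{v\mid\infty}\max(|a|_v^3,|b|_v^2)^{d_v}$, where $\fu$ is the ideal of largest norm with $\fu^4\mid a$ and $\fu^6\mid b$. Put
\[
\cB(X)=\{(a,b)\in\cO^2:\ |a|_v^3,\ |b|_v^2\le X^{1/d}\text{ for all }v\mid\infty\}.
\]
Fix integral representatives of the ideal classes. Fix also a positive integer $\ell_0$ divisible by all of them, by $24$, and by the different $\fD$. By rescaling a model we can make $\fu$ one of the representatives, and then balance the infinite places with a unit. Thus each $E\in\cE(X)$ has a model in $\cB(c_KX)$ which is minimal at every $\fp\nmid\ell_0$.

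For any $(a,b)\in\cO^2$, singular or not, and any $\fp\nmid\ell_0$, set
\[
\lambda_{a,b}(\fp)=-\nm\fp^{-1/2}\sum_{x\bmod\fp}\leg{f(x)}{\fp}.
\]
We define multiplicative functions $\mu_{a,b}$ and $\lambda_{a,b}$, supported on ideals prime to $\ell_0$, by
\[
\sum_{j\ge0}\mu_{a,b}(\fp^j)x^j=1-\lambda_{a,b}(\fp)x+\mathbf 1_{\fp\nmid\Delta}\,x^2=\Big(\sum_{j\ge0}\lambda_{a,b}(\fp^j)x^j\Big)^{-1}.
\]
Both are bounded by the divisor function. For the models just chosen they are the Dirichlet coefficients of $1/L(s,E)$ and $L(s,E)$ away from $\ell_0$.

\begin{theorem}\label{mean}
There is $C_0=C_0(K)$ such that, for every real smooth $W$ supported in $[\frac14,1]$, all $X,N\ge1$ and all $t\in\bR$,
\[
\sum_{(a,b)\in\cB(X)}\bigg|\sum_{\fn}\frac{\mu_{a,b}(\fn)}{\nm\fn^{1/2+it}}W\Big(\frac{\nm\fn}{N}\Big)\bigg|^2\ll(1+|t|)^{C_0}(X+N^2)^{\frac56+\eps}.
\]
The implied constant depends only on $K$, $\eps$ and bounds for finitely many derivatives of $W$.
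\end{theorem}

Modularity plays no part in Theorem \ref{mean}. The theorem gives square-root cancellation up to $N=X^{1/2}$, which is exactly the length of the approximate functional equation.

Here is the idea when $K=\bQ$. For squarefree $q$ prime to $6$, the coefficient $\lambda_{a,b}(q)$ is a complete character sum multiplied by the M\"obius function of $q$. In $\mu_{a,b}(q)$ the M\"obius function disappears. So, after expanding the square and applying Poisson summation in $a$ and $b$, we meet
\[
\sum_{h,k,m,n}\leg{k}{mn}\exp\Big(2\pi i\,\frac{h^3\bar k^2}{mn}\Big)
\]
with a \emph{smooth} weight in every variable. Reciprocity changes the modulus from $mn$ to $k^2$, and we apply Poisson summation in $h,m,n$ together. The phase $h^3/mn$ is homogeneous of degree one, and this confines the dual variables to $h'^3+27m'n'\equiv0\pmod{k^2}$. The divisor bound is enough to count the solutions.

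The first Poisson summation and the reciprocity step are those of Young \cite{You} and Baier and Zhao \cite{BZ}, who used them for prime moduli. Our induction for removing common factors of $m$ and $n$ is modelled on Heath-Brown's in \cite{HB95}, and we return from $1/L$ to $L$ by his identity \cite{HB82}. The absorption of the M\"obius function into character sums also underlies the zero-free half-plane for Dirichlet $L$-functions announced in \cite{OAIb}. None of our proofs depends on an announced result.

Section \ref{counting} contains the local computations and an estimate for short sums. Theorem \ref{mean} is proved in Section \ref{meansquare}, and the results on zeros and ranks are deduced in Section \ref{distribution}.

\section{Counting points modulo ideals}\label{counting}

Implied constants may depend on $K$, on $\eps$ and on fixed test functions. We use the following standard facts without comment. A fractional ideal $\fa$ has $O(\prod_vR_v^{d_v}/\nm\fa)$ non-zero elements with $|x|_v\le R_v$ for all $v\mid\infty$. A non-zero integer of $K$ whose conjugates are at most $X^{O(1)}$ has $O(X^\eps)$ divisors with the same property. There are $O(X^\eps)$ ideals of norm at most $X^{O(1)}$ composed of primes dividing such an integer.

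Let $K_\infty=K\otimes\bR$. Let $\prod_v\psi_v$ be the additive character of the ad\`eles which is trivial on $K$ and has $\psi_\infty(x)=\exp(-2\pi i\Tr x)$. The conductor of $\psi_\fp$ is $\fD^{-1}\cO_\fp$. Give $\cO_\fp$ and $K_\infty/\cO$ volume one, and take Fourier transforms with the kernel $\psi_v(-x\cdot\xi)$. If $F$ is a Schwartz function on $K_\infty^r$ and $\phi$ is a locally constant function on $\prod_\fp\cO_\fp^r$, then Poisson summation reads
\begin{equation}\label{poisson}
\sum_{x\in\cO^r}F(x)\phi(x)=\sum_{\xi\in K^r}\widehat F(\xi)\widehat\phi(\xi).
\end{equation}

\subsection{At a single prime}
For $\fq$ prime to $\ell_0$ let
\[
\nu(\fq)=\nm\fq^{-1}\#\{(x,y)\bmod\fq: y^2\equiv f(x)\},
\]
and let $A_{a,b}$ be the multiplicative function with $A_{a,b}(\fp^j)=\nu(\fp^j)-\nu(\fp^{j-1})$. If $\psi$ is any primitive additive character of $\cO/\fq$, orthogonality gives
\begin{equation}\label{Aformula}
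A_{a,b}(\fq)=\nm\fq^{-2}\sum_{r\in(\cO/\fq)^\times}\ \sum_{x,y\bmod\fq}\psi\big(r(f(x)-y^2)\big).
\end{equation}
We shall use $A_{a,b}(\fq)$ as a substitute for $\mu_{a,b}(\fq)\nm\fq^{-1/2}$, because its Fourier transform is simple for every modulus. The next lemma compares the two.

\begin{lemma}\label{local}
Let $(a,b)\in\cO^2$, $\fp\nmid\ell_0$ and $q=\nm\fp$.
\begin{enumerate}
\item $A_{a,b}(\fp)=\mu_{a,b}(\fp)q^{-1/2}$.
\item If $\fp\nmid\Delta$, then $A_{a,b}(\fp^j)=0$ for $j\ge2$.
\item $|A_{a,b}(\fp^j)|\le6q^{i}$, where $i$ is the largest integer with $6i\le j$, $\fp^{4i}\mid a$ and $\fp^{6i}\mid b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate and (2) is Hensel's lemma. For (3), let $\pi$ be a uniformizer, and let $\rho(s)$ be the number of roots of $f$ modulo $\fp^s$. Let $e=e(s)$ be the largest integer with $3e\le s$, $\fp^{2e}\mid a$ and $\fp^{3e}\mid b$. We claim that
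\begin{equation}\label{roots}
\rho(s)\le3q^{\lfloor(s+e)/2\rfloor}.
\end{equation}
Every root is divisible by $\pi^e$. Hence $\rho(s)$ is $q^{2e}$ times the number of roots of $\pi^{-3e}f(\pi^ex)$ modulo $\fp^{s-3e}$, and we may assume $e=0$. The claim is clear for $s\le2$, so let $s\ge3$. A simple root modulo $\fp$ has one lift. A double root has at most $2q^{\lfloor s/2\rfloor}$ lifts, since they solve a congruence of the form $(x-x_0)^2\equiv\delta$. If the root is triple, then $\fp$ divides $a$ and $b$, and there are no lifts unless $\fp^2\mid b$. In that case $\pi^{-2}f(\pi x)$ reduces to a polynomial of degree at most one, which is non-zero because $e=0$. So $\rho(s)\le q$, and (\ref{roots}) follows.

Take $\fq=\fp^j$ in (\ref{Aformula}). The sum over $y$ is $\leg r\fp^jq^{j/2}$ times a constant of modulus one. The sum over $r$ is then a Ramanujan sum for even $j$ and a Gauss sum for odd $j$. This gives
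\[
|A_{a,b}(\fp^j)|\le
\begin{cases}
q^{-j/2}\big(\rho(j)+\rho(j-1)\big)&\text{if $j$ is even},\\
q^{-(j-1)/2}\rho(j-1)&\text{if $j$ is odd}.
\end{cases}
\]
By (\ref{roots}), both are at most $6q^{\lfloor e(j)/2\rfloor}=6q^i$.
\end{proof}

\subsection{At finitely many primes}
Short sums can be handled by the equidistribution of $b$ in residue classes, in the spirit of \cite{HB04,CJ}.

\begin{lemma}\label{short}
Fix an integer $k\ge1$, and let $g_{a,b}$ be either $\lambda_{a,b}$ or $\mu_{a,b}$. If $N^k\le X^{1/4}$ and $|z_\fn|\le1$, then
\[
\sum_{(a,b)\in\cB(X)}\bigg|\sum_{\nm\fn\le N}\frac{z_\fn\,g_{a,b}(\fn)}{\nm\fn^{1/2}}\bigg|^{2k}\ll_kX^{\frac56+\eps}.
\]
\end{lemma}

\begin{proof}
Fix $a$. Majorize the range of $b$ by $F(X^{-1/(2d)}b)$, where $F\ge0$ is a Schwartz function whose Fourier transform is supported where $\nm\xi<\nm\fD^{-1}$. Expand the power. The product $g_{a,b}(\fn_1)\cdots g_{a,b}(\fn_{2k})$ is periodic in $b$ modulo $\fq=\fn_1\cdots\fn_{2k}$, and $\nm\fq\le X^{1/2}$. So only $\xi=0$ contributes to (\ref{poisson}). Since $\lambda_{a,b}(\fp)$ has mean zero over $b$, the mean of the product vanishes unless $\fq$ is squarefull. The sum of $\nm\fq^{-1/2}$ over squarefull $\fq$ of norm at most $X$ is $O(X^\eps)$. Summing over the $O(X^{1/3})$ values of $a$ proves the lemma.
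\end{proof}

\section{The mean square of the reciprocal $L$-function}\label{meansquare}

Fix a smooth compactly supported $w:K_\infty^2\to[0,1]$ which equals $1$ when all $|a|_v,|b|_v\le1$, and put $w_X(a,b)=w(X^{-1/(3d)}a,X^{-1/(2d)}b)$. Most of this section is spent on the following estimate.

\begin{proposition}\label{key}
Let $\fr$ be an ideal prime to $\ell_0$, and let $\Phi$ be a function on $(\cO/\fr)^2$ with $|\Phi|\le1$. Let $W$ be as in Theorem \ref{mean}, and let $1\le M,N\le X^{1/2}$. Then
\begin{multline*}
\sum_{a,b\in\cO}w_X(a,b)\Phi(a,b)\sum_{(\fm\fn,\ell_0\fr)=1}A_{a,b}(\fm\fn)\Big(\frac{\nm\fn}{\nm\fm}\Big)^{it}W\Big(\frac{\nm\fm}{M}\Big)W\Big(\frac{\nm\fn}{N}\Big)\\
\ll\big(\nm\fr(1+|t|)\big)^{C_0}X^{\frac56+\eps},
\end{multline*}
where $C_0$ depends only on $K$.
\end{proposition}

Put $\cL=\nm\fr(1+|t|)X^\eps$. We write $U\lesssim V$ if $U\ll\cL^{O(1)}V$ with an exponent depending only on $K$. We must show that the sum is $\lesssim X^{5/6}$. This is trivial if $\cL>X$, so assume $\cL\le X$. A quantity is \emph{negligible} if it is $O(X^{-B})$ for every $B$. Set
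\[
Q=MN\le X,\qquad M_1=M^{1/d},\qquad N_1=N^{1/d},\qquad Q_1=Q^{1/d}.
\]
Choose $\ell\in\cO$ such that $(\ell)$ is $\ell_0\fr$ times a class representative and $|\ell|_v\asymp\nm\fr^{1/d}$ for all $v\mid\infty$. Its prime factors are those of $\ell_0\fr$.

\subsection{Reciprocity}
We may restrict $\fm$ and $\fn$ to fixed ideal classes. Then $\fm\fc_1=(m)$ and $\fn\fc_2=(n)$ for fixed representatives $\fc_1,\fc_2$. Choose a smooth function $\omega$ on $K_\infty^\times$ with $\sum_{u\in\cO^\times}\omega(ux)=1$, which is invariant under positive real scalars and supported where the $|x|_v$ are comparable. We replace the sums over $\fm,\fn$ by sums over $m,n\in\cO$ with the weight $\omega(m)\omega(n)$. Then $|m|_v\asymp M_1$ and $|n|_v\asymp N_1$.

Put $\fq=\fm\fn$ and apply (\ref{poisson}) to the sum over $(a,b)$. Let $\widehat\Phi$ be the transform of $\Phi$ as a function on $\prod_{\fp\mid\ell}\cO_\fp^2$. It is bounded by $1$, invariant under integral translations, and supported on $\ell^{-1}\prod_{\fp\mid\ell}\cO_\fp^2$. Hence the frequencies are $\xi=(h,k)/(\ell mn)$ with $h,k\in\cO$. Use (\ref{Aformula}) with $\psi(x)=\prod_{\fp\mid\fq}\psi_\fp(x/(\ell mn))$. Averaging over $a$ and $b$ modulo $\fq$ forces $r\equiv k$ and $rx\equiv h$. So the transform of $A_{a,b}(\fq)$ vanishes unless $(k,\fq)=1$. In particular $k=0$ occurs only for $\fq=(1)$, and contributes $\lesssim X^{5/6}$. For $k\ne0$ prime to $\fq$, the transform is
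\begin{equation}\label{Ahat}
\nm\fq^{-2}\prod_{\fp\mid\fq}\psi_\fp\Big(\frac{h^3}{cmn}\Big)\sum_{y\bmod\fq}\psi(-ky^2),\qquad\text{where }c=\ell k^2.
\end{equation}

For $x\in K_v^\times$, let $\gamma_v(x)$ be the Weil index of $y\mapsto\psi_v(xy^2)$. We recall its properties from \cite{Wei}. It has modulus one and depends only on the square class of $x$, and $\prod_v\gamma_v(x)=1$ for $x\in K^\times$. If $\fp\nmid\ell_0$ and $\ord_\fp x=-j\le0$, then
\[
\gamma_\fp(x)=\nm\fp^{-j/2}\sum_{y\bmod\fp^j}\psi_\fp(xy^2).
\]
For such $\fp$ it follows that $\gamma_\fp(ux)=\leg u\fp^{\ord_\fp x}\gamma_\fp(x)$ for every unit $u$ and every $x$.

Thus (\ref{Ahat}) equals $\nm\fq^{-3/2}\prod_{\fp\mid\fq}\chi_\fp$, where
\[
\chi_v=\gamma_v(-k\ell mn)\,\psi_v\Big(\frac{h^3}{cmn}\Big).
\]
We have $\prod_v\chi_v=1$, and $\chi_\fp=1$ for $\fp\nmid\ell k\fq$. Therefore
\[
\prod_{\fp\mid\fq}\chi_\fp=\prod_{v\mid\infty}\overline{\chi_v}\prod_{\fp\mid\ell k}\overline{\chi_\fp}.
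\]

Fix $k$, and put $\cR=\prod_{\fp\mid\ell k}\cO_\fp$ and $\psi_\cR=\prod_{\fp\mid\ell k}\psi_\fp$. The remaining conditions on $m$ and $n$ say exactly that $m\cR=\fc_1\cR$ and $n\cR=\fc_2\cR$. Define $\theta$ on $\cR^3$ by
\[
\theta(h,m,n)=\widehat\Phi\Big(\frac{(h,k)}{\ell mn}\Big)\prod_{\fp\mid\ell k}\overline{\gamma_\fp(-k\ell mn)}
\]
when these conditions hold, and by $\theta=0$ otherwise. Put
\[
\phi(h,m,n)=\theta(h,m,n)\,\psi_\cR\Big(-\frac{h^3}{cmn}\Big).
\]
The terms with the given $k$ add up to
\[
X^{5/6}Q^{-3/2}\sum_{h,m,n\in\cO}V(h,m,n)\,\psi_\infty\Big(-\frac{h^3}{cmn}\Big)\phi(h,m,n).
\]
Here $V$ is the product of
\[
\widehat w\Big(\frac{X^{1/(3d)}h}{\ell mn},\frac{X^{1/(2d)}k}{\ell mn}\Big)
\]
with $(Q/\nm\fq)^{3/2}$, with the weights in $m$ and $n$, and with the locally constant factors $\overline{\gamma_v}$ for $v\mid\infty$. It is a bounded smooth function on $K_\infty^3$.

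At each $v\mid\infty$ we make a smooth dyadic partition in $|h|_v$, with sizes
\[
H_v=2^j(|c|_vQ_1)^{1/3},\qquad j\ge0.
\]
The piece with $j=0$ is supported on $|h|_v\le H_v$, and the others on $|h|_v\asymp H_v$. Write $H=(H_v)$ and $\nm H=\prod H_v^{d_v}$, and let $F_H$ be the corresponding piece of $V\psi_\infty(-h^3/(cmn))$. By the decay of $\widehat w$, up to a negligible error we may assume
\begin{equation}\label{ranges}
|k|_v\lesssim(QX^{-1/2})^{1/d},\qquad H_v\lesssim(QX^{-1/3})^{1/d}\qquad(v\mid\infty).
\end{equation}
For $j=0$ the second bound follows from the first. There are $\lesssim1$ choices of $H$ for each $k$. By a second application of (\ref{poisson}), it remains to prove that
\begin{equation}\label{goal}
\sum_{k\neq0}\sum_H\sum_{h',m',n'\in K}|\widehat{F_H}(\xi)\,\widehat\phi(\xi)|\lesssim Q^{3/2},\qquad\xi=\frac{(h',m',n')}{c}.
\end{equation}
Both transforms have the phase $-\Psi/c$, where
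\[
\Psi(h,m,n)=\frac{h^3}{mn}+h'h+m'm+n'n.
\]
We also put $D=h'^3+27m'n'$.

\subsection{The finite places}
For an ideal $\fa$ we write $\fa\dv x$ if $\fa$ divides $\ell^Jx$, where $J$ is an absolute constant which may increase from one use to the next. On the support of $\theta$, each of $2,3,m,n$ divides $\ell$ in $\cR$. These factors may therefore be ignored in such relations. For $\fg\mid k$ put $\fg_2=(\fg^2,k)$ and $\fg_3=(\fg^3,k)$.

\begin{lemma}\label{finite}
We have $\widehat\phi(\xi)=0$ unless $h',m',n'\in\ell^{-4}\cO$. Moreover:
\begin{enumerate}
\item For all $\xi$,
\[
\widehat\phi(\xi)\lesssim\frac1{\nm k^2}\sum_{\substack{\fe\mid k,\ \fg\mid k\\ \fg_2\dv h',\ \ k^2\fe^{-1}\dv D}}\frac{\nm{\fg_2\fg_3}}{\nm{\fe\fg}}.
\]
\item If $h'm'n'=0$, then $\widehat\phi(\xi)=0$ unless $k\dv m'$ and $k\dv n'$.
\item Let $\fk_\ell$ be the part of $(k)$ supported on the primes dividing $\ell$. Let $\fk_0$ be the product of the primes $\fp\nmid\ell$ with $\ord_\fp k\in\{1,2\}$. If $h'=0$, then
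\[
\widehat\phi(\xi)\lesssim\nm k^{-2/3}\nm{\fk_\ell}^{1/6}\nm{\fk_0}^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The transform vanishes unless $h',m',n'$ are integral at all $\fp\nmid\ell k$, and then it equals $\int_{\cR^3}\theta\,\psi_\cR(-\Psi/c)$. We use two symmetries of $\theta$.

First, $\theta$ is invariant under translation by $y\in\ell^4k\cR^3$. Such a translation multiplies $m$ and $n$ by elements of $1+\ell^3k\cR$, which are squares of units, and it changes the argument of $\widehat\Phi$ by an integral vector. On the support of $\theta$ we also have $\Psi(x+y)\equiv\Psi(x)+y\cdot\nabla\Psi(x)\pmod{c\cR}$. Averaging over $y$ restricts the integral to the set $\cZ$ of points in the support of $\theta$ at which the three partial derivatives
\begin{equation}\label{grad}
\delta_1=h'+\frac{3h^2}{mn},\qquad\delta_2=m'-\frac{h^3}{m^2n},\qquad\delta_3=n'-\frac{h^3}{mn^2}
\end{equation}
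lie in $k\ell^{-3}\fD^{-1}\cR$. This proves the first assertion. If $h'm'n'=0$, then (\ref{grad}) gives $k\dv h^3$ on $\cZ$, and (2) follows.

Second, $\theta$ and $\cZ$ are invariant under dilation by $\rho\in\cR^\times$ with $\rho\equiv1\pmod{\ell^3\cR}$, while $\Psi(\rho x)=\rho\Psi(x)$. Consider the average of $\psi_\fp(-\rho\Psi/c)$ over $\rho$. For $\fp\nmid\ell$ it is $1$ if $\Psi/c$ is integral, $-1/(\nm\fp-1)$ if $\ord_\fp(\Psi/c)=-1$, and $0$ otherwise. For $\fp\mid\ell$ it vanishes unless $\ell^4\Psi/c$ is integral at $\fp$. Hence
\begin{equation}\label{dilate}
\widehat\phi(\xi)\lesssim\sum_{\fe\mid k}\frac1{\nm\fe}\operatorname{vol}\{x\in\cZ:k^2\fe^{-1}\dv\Psi(x)\}.
\end{equation}
Euler's identity gives $\Psi=h\delta_1+m\delta_2+n\delta_3$. Substituting (\ref{grad}) into the definition of $D$, we find
\[
D=\frac{27h^3}{m^2n^2}\,\Psi-\frac{9h^2}{mn}\,\delta_1^2+\delta_1^3+27\delta_2\delta_3 .
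\]
So the set in (\ref{dilate}) is empty unless $k^2\fe^{-1}\dv D$.

Now consider the part of $\cZ$ on which $(h,k)=\fg$. By (\ref{grad}) it is empty unless $\fg_2\dv h'$. Fix $m$. Since $m\delta_2-n\delta_3=mm'-nn'$, any two admissible values $n,\tilde n$ satisfy $k\dv(n-\tilde n)n'$, and hence $k\dv(n-\tilde n)h^3$. Thus $n$ lies in a set of measure $\lesssim\nm{\fg_3}/\nm k$.

Fix $n$ as well. Any two admissible values $h,\tilde h$ satisfy $k\dv(h-\tilde h)(h+\tilde h)$. Let $e=\ord_\fp k$ and $i=\ord_\fp\fg$. If $2i\ge e$, we use only that $\fp^i\mid h$. If $2i<e$, one of $h\pm\tilde h$ has order at most $i+\ord_\fp2$, so $h$ lies in at most two classes modulo $\fp^{e-i-O(\ord_\fp\ell)}$. Combining the primes, we see that $h$ lies in a set of measure $\lesssim\nm{\fg_2}/(\nm\fg\,\nm k)$. This proves (1).

For (3), write the integral as the product of an integral over $\prod_{\fp\mid\ell}\cO_\fp^3$ and of one integral for each other prime dividing $k$. In the first, the translation argument gives $\fk_\ell\dv h^2$, so this factor is $\lesssim\nm{\fk_\ell}^{-1/2}$. Let $\fp\nmid\ell$, $e=\ord_\fp k\ge1$ and $q=\nm\fp$. Up to a constant of modulus one, the factor at $\fp$ is
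\begin{equation}\label{localfactor}
\iint_{m,n\in\cO_\fp^\times}\leg{mn}{\fp}^e\psi_\fp\Big(-\frac{m'm+n'n}{c}\Big)I\Big(\frac1{cmn}\Big)dm\,dn,
\end{equation}
where $I(z)=\int_{\cO_\fp}\psi_\fp(-zh^3)\,dh$. If $\ord_\fp z\le-2$, the units contribute nothing to $I(z)$, so $I(z)=q^{-1}I(\pi^3z)$ for a uniformizer $\pi$. For units $u$, the function $I(u/\pi)$ is a combination of at most two characters of order three, with coefficients of modulus $q^{-1/2}$. Hence (\ref{localfactor}) has modulus at most $2q^{-2e/3}$.

If $e=1$ or $2$, the integrals over $m$ and $n$ both involve a non-trivial character modulo $\fp$, quadratic or cubic respectively. Each is then at most $q^{-1/2}$. This gives the bounds $q^{-2}$ and $2q^{-5/2}$, and both are at most $2q^{-2e/3-1}$. Part (3) follows.
\end{proof}

\subsection{The infinite places}

\begin{lemma}\label{infinite}
Apart from an error whose sum over $h',m',n'\in\ell^{-4}\cO$ is negligible, we have
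\[
\widehat{F_H}(\xi)\lesssim\frac{\nm k^2Q^2}{\nm H^2},
\]
and $\widehat{F_H}(\xi)$ vanishes unless, for every $v\mid\infty$,
\[
|h'|_v\lesssim\frac{H_v^2}{Q_1},\qquad|m'|_v\lesssim\frac{H_v^3}{M_1Q_1},\qquad|n'|_v\lesssim\frac{H_v^3}{N_1Q_1},\qquad|D|_v\lesssim\frac{|k|_vH_v^{9/2}}{Q_1^{5/2}}.
\]
If $h'm'n'=0$, it also vanishes unless $H_v^3\lesssim|k|_v^2Q_1$ for every $v\mid\infty$.
\end{lemma}

\begin{proof}
At each $v$ substitute $(h,m,n)=(H_vx,M_1y,N_1z)$. The Jacobian is $\nm HQ$. We have $\Psi/c=\zeta_v\Psi_v$, where $Z_v:=|\zeta_v|_v=H_v^3/(|c|_vQ_1)\ge1$ and
\[
\Psi_v=\frac{x^3}{yz}+\alpha_1x+\alpha_2y+\alpha_3z,\qquad
(\alpha_1,\alpha_2,\alpha_3)=\Big(\frac{h'Q_1}{H_v^2},\frac{m'M_1Q_1}{H_v^3},\frac{n'N_1Q_1}{H_v^3}\Big).
\]
The amplitude is supported on $|x|\le1$ and $|y|,|z|\asymp1$, with $|x|\asymp1$ if $Z_v>1$. By (\ref{ranges}), its derivatives of order $j$ are $O_j(\cL^{C_1j})$ for some $C_1=C_1(K)$.

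Cut the support smoothly into boxes with sides $\asymp Z_v^{-1/2}$ in the coordinates at $v$. When a box is rescaled to unit size, all derivatives of the phase of order at least two become $O(1)$. Suppose that $Y=\max_vZ_v^{1/2}|\nabla\Psi_v|$ exceeds $\cL^{C_1+1}$ at some point of the box. Then each integration by parts in a suitable coordinate saves a factor $\cL^{C_1}/Y$. Such boxes are negligible, even after summation over the frequencies. What remains is $O(\nm HQ)$ times the volume of the set on which
\begin{equation}\label{stationary}
|\nabla\Psi_v|\lesssim Z_v^{-1/2}\qquad\text{for all }v\mid\infty.
\end{equation}

The gradient $(g_1,g_2,g_3)$ of $x^3/(yz)$ is bounded and satisfies $g_1^3=27g_2g_3$. So (\ref{stationary}) implies $\alpha_i\lesssim1$ and $\alpha_1^3+27\alpha_2\alpha_3\lesssim Z_v^{-1/2}$. These are the four stated conditions. If $Z_v>1$, then every $|g_i|\asymp1$. Hence the vanishing of some $\alpha_i$ forces $Z_v\lesssim1$, which is the last assertion.

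Finally, $x=-3zg_3/g_1$ and $y=3x^2/(zg_1)$. So for fixed $z$, condition (\ref{stationary}) confines $x$ and $y$ to sets of diameter $\lesssim Z_v^{-1/2}$; this is trivial when $Z_v=1$. The volume is therefore $\lesssim\prod_vZ_v^{-d_v}\lesssim\nm k^2Q/\nm H^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We prove (\ref{goal}). Fix $k$ and $H$. If $h'm'n'=0$, the two lemmas and (\ref{ranges}) give $k\dv m'$ and
\[
|m'/k|_v\lesssim|k|_v/M_1\lesssim(NX^{-1/2})^{1/d}\le1,
\]
and likewise for $n'$. In this case there are $\lesssim1$ choices for $(m',n')$.

Suppose first that $h'\ne0$, and fix $\fe$ and $\fg$ in Lemma \ref{finite}(1). There are $\lesssim\nm H^2/(Q\nm{\fg_2})$ choices for $h'$. The number of choices for $D$ is
\[
\lesssim1+\frac{\nm\fe\,\nm H^{9/2}}{\nm k\,Q^{5/2}}\lesssim\nm\fe\Big(1+\frac{Q^2}{\nm kX^{3/2}}\Big).
\]
Together $h'$ and $D$ determine $m'n'$. This leaves $\lesssim1$ choices for $(m',n')$, by the divisor bound if $m'n'\ne0$ and by the last paragraph otherwise. So the terms with $h'\ne0$ contribute
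\[
\lesssim Q\Big(1+\frac{Q^2}{\nm kX^{3/2}}\Big)\sum_{\fg\mid k}\frac{\nm{\fg_3}}{\nm\fg}.
\]
Each ideal $(k)$ arises from $\lesssim1$ elements $k$. Summing over $\fg$, then over $\fg_3\mid\fg^3$, and then over the multiples of $\fg_3$, we obtain
\[
\sum_{\nm k\le Y}\sum_{\fg\mid k}\frac{\nm{\fg_3}}{\nm\fg}\lesssim Y .
\]
Since $\nm k\lesssim QX^{-1/2}$, a dyadic decomposition bounds the total by
\[
\lesssim Q^2X^{-1/2}+Q^3X^{-3/2}\ll Q^{3/2}.
\]

Now let $h'=0$. Then $\nm H^3\lesssim\nm k^2Q$, and trivially $\widehat{F_H}\ll\nm HQ$. By Lemma \ref{finite}(3), each $k$ contributes $\lesssim Q^{4/3}\nm{\fk_\ell}^{1/6}/\nm{\fk_0}$. By Rankin's trick, the sum of $\nm{\fk_\ell}^{1/6}/\nm{\fk_0}$ over ideals of norm at most $Y$ is at most
\[
Y^{\frac13+\eps}\prod_{\fp\mid\ell}\big(1-\nm\fp^{-1/6}\big)^{-1}\prod_{\fp\nmid\ell}\big(1+O(\nm\fp^{-4/3}+\nm\fp^{-1-3\eps})\big)\lesssim Y^{\frac13}.
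\]
The total is $\lesssim Q^{4/3}(QX^{-1/2})^{1/3}\le Q^{3/2}$. This proves (\ref{goal}).
\end{proof}

\subsection{Proof of Theorem \ref{mean}}
By enlarging $X$ we may assume $N\le X^{1/2}$. Denote the inner sum by $S_{a,b}(N)$. It vanishes for $N\le1$ and is always $O(N^{1/2+\eps})$. Call $\kappa\ge0$ \emph{admissible} if, for every $W$ and $\eps$,
\begin{equation}\label{admissible}
\sum_{(a,b)\in\cB(X)}|S_{a,b}(N)|^2\ll(1+|t|)^{C_0}X^{\frac56+\eps}N^\kappa\qquad(1\le N\le X^{1/2}).
\end{equation}
Clearly $1$ is admissible, and we must show that arbitrarily small $\kappa$ are.

If $\kappa$ is admissible, then (\ref{admissible}) also holds for $S^*_{a,b}(N)=\sup_{N'\le N}|S_{a,b}(N')|$. Indeed,
\[
S^*_{a,b}(N)^2\le2\int_1^N|S_{a,b}(y)\widetilde S_{a,b}(y)|\frac{dy}y,
\]
where $\widetilde S$ is formed with the weight $xW'(x)$.

Put $g(\fn)=\mu_{a,b}(\fn)\nm\fn^{-1/2}$. For each $\fp\nmid\ell_0$ take two variables $x_\fp,y_\fp$, and set
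\[
\cG_\fp=\sum_{i,j\ge0}g(\fp^i)g(\fp^j)x_\fp^iy_\fp^j,\qquad\cD_\fp=\sum_{i,j\ge0}A_{a,b}(\fp^{i+j})x_\fp^iy_\fp^j,\qquad\cC_\fp=\cG_\fp-\cD_\fp.
\]
By Lemma \ref{local}(1), $\cC_\fp$ has no terms of degree less than two. Write $x^\fm=\prod x_\fp^{\ord_\fp\fm}$. Then $|S_{a,b}(N)|^2$ is the image of $\prod_\fp\cG_\fp$ under the linear map
\begin{equation}\label{functional}
x^\fm y^\fn\longmapsto\Big(\frac{\nm\fn}{\nm\fm}\Big)^{it}W\Big(\frac{\nm\fm}N\Big)W\Big(\frac{\nm\fn}N\Big).
\end{equation}
Define $\alpha(\fu,\fv)$ by $\prod_\fp(1+\cC_\fp)=\sum\alpha(\fu,\fv)x^\fu y^\fv$. Expanding $\prod_\fp(\cD_\fp+\cC_\fp)$ gives
\begin{equation}\label{expand}
\prod_\fp\cG_\fp=\sum_{\fu,\fv}\alpha(\fu,\fv)x^\fu y^\fv\prod_{\fp\nmid\fu\fv}\cD_\fp.
\end{equation}
Fix $0<\eta<1$ and put $Z=N^\eta$. We apply (\ref{functional}) to (\ref{expand}), multiply by $w_X(a,b)$, and sum over $(a,b)$.

As a function of $(a,b)$, the coefficient $\alpha(\fu,\fv)$ is periodic modulo $\fu\fv$ and is $O(\nm{\fu\fv})$. By Proposition \ref{key}, the terms with $\nm{\fu\fv}\le Z$ contribute
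\begin{equation}\label{head}
\ll Z^{C_0+3}(1+|t|)^{C_0}X^{\frac56+\eps}.
\end{equation}

Write the sum of the other terms of (\ref{expand}) as $\big(\prod_\fp\cG_\fp\big)\sum\beta(\fa_1,\fa_2)x^{\fa_1}y^{\fa_2}$. Its image under (\ref{functional}) has modulus at most
\begin{equation}\label{tail}
\sum_{\fa_1,\fa_2}|\beta(\fa_1,\fa_2)|\,\Big|S_{a,b}\Big(\frac N{\nm{\fa_1}}\Big)S_{a,b}\Big(\frac N{\nm{\fa_2}}\Big)\Big|.
\end{equation}
Since $\cD_\fp\cG_\fp^{-1}=1-\cC_\fp\cG_\fp^{-1}$, the series with coefficients $\beta$ is majorized by $\prod_\fp(1+2|\cC_\fp|\,|\cG_\fp^{-1}|)$, where absolute values are taken coefficientwise. Put $\fa=\fa_1\fa_2$. It follows that $\beta(\fa_1,\fa_2)=0$ unless $\fa$ is squarefull and $\nm\fa>Z$. By Lemma \ref{local},
\[
\beta(\fa_1,\fa_2)\ll\nm\fa^\eps\,\nm\fw\,\nm{\fa'}^{-1/2}.
\]
Here $\fa'$ is the part of $\fa$ prime to $\Delta$, and $\fw$ is the ideal of largest norm with $\fw^6\mid\fa$, $\fw^4\mid a$ and $\fw^6\mid b$.

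The pairs with $\Delta=0$ have the form $(-3u^2,2u^3)$ with $3u\in\cO$, so there are $O(X^{1/6})$ of them. For each, (\ref{tail}) is
\[
\ll NX^\eps\prod_{\nm\fp\le N}\Big(1+\sum_{j\ge2}\nm\fp^{\lfloor j/6\rfloor-j/2}\Big)\ll X^{\frac12+2\eps}.
\]
Their contribution is absorbed by (\ref{head}).

If $\Delta\ne0$, the sum of $\nm{\fa'}^{-1/2}$ over squarefull $\fa$ of norm at most $X$ is $O(X^\eps)$. Split (\ref{tail}) into dyadic ranges $D_i\le\nm{\fa_i}<2D_i$ with $1\le D_i\le N$. The contribution of the pairs with $\Delta\neq0$ is then
\begin{equation}\label{tail2}
\ll X^\eps\sum_{\fw}\nm\fw\sum_{\substack{D_1,D_2\\4D_1D_2\ge\max(Z,\nm\fw^6)}}\ \sum_{\substack{(a,b)\in\cB(O(X))\\ \fw^4\mid a,\ \fw^6\mid b}}S^*_{a,b}\Big(\frac N{D_1}\Big)S^*_{a,b}\Big(\frac N{D_2}\Big).
\end{equation}
Choose $\varpi\in K$ such that $(\varpi)=\fw\fc^{-1}$ for a class representative $\fc$, and $|\varpi|_v\asymp\nm\fw^{1/d}$ for $v\mid\infty$. Then $(a',b')=(a\varpi^{-4},b\varpi^{-6})$ lies in $\cB(O(X\nm\fw^{-12}))$. The function $\mu_{a,b}$ is obtained from $\mu_{a',b'}$ by deleting the Euler factors at the primes dividing $\fw$. Hence
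\[
S^*_{a,b}(y)\le\prod_{\fp\mid\fw}\big(1-\nm\fp^{-1/2}\big)^{-2}S^*_{a',b'}(y)\ll X^\eps S^*_{a',b'}(y).
\]

Suppose that $\kappa$ is admissible. We apply Cauchy's inequality, and then (\ref{admissible}) with length $N/D_i$ and with a constant multiple of $X/\min(\nm\fw^{12},D_i^2)$ in place of $X$. The product of the two minima is $\gg\nm\fw^{12}$. So the innermost sum in (\ref{tail2}) is
\[
\ll(1+|t|)^{C_0}X^{\frac56+\eps}\nm\fw^{-5}N^\kappa Z^{-\kappa/2},
\]
and the sum over $\fw$ converges. Together with (\ref{head}), this shows that
\[
\max\big((C_0+3)\eta,\ (1-\eta/2)\kappa\big)
\]
is admissible. After finitely many iterations we find that $(C_0+3)\eta$ is admissible. Only finitely many derivatives of $W$ have been used, and $\eta$ is arbitrary, so the theorem follows. \qed

\section{The distribution of zeros and of analytic ranks}\label{distribution}

Let $E\in\cE(X)$ be modular. Let $N_E$ be the norm of its conductor multiplied by $\nm\fD^2$, so that $N_E\ll X$. Put
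\[
\Gamma_E(s)=N_E^{s/2}\big((2\pi)^{-s}\Gamma(s+\tfrac12)\big)^d,\qquad\Lambda(s)=\Gamma_E(s)L(s,E).
\]
Modularity is used only through the following facts. The function $\Lambda$ is entire and bounded in vertical strips, and $\Lambda(s)=\pm\Lambda(1-s)$. In particular $L(s,E)\ll(X(1+|s|))^{O(1)}$ in any fixed strip.

Choose a model $(a,b)\in\cB(c_KX)$ as in Section \ref{intro}, and write
\[
L(s,E)=L_0(s)L_1(s),\qquad L_1(s)=\sum_\fn\lambda_{a,b}(\fn)\nm\fn^{-s}.
\]
The finite Euler product $L_0$ satisfies $|L_0(s)|\asymp1$ for $\Re s\ge\frac12$.

We may suppose that $X$ is large. Let $\frac12\le\sigma_0\le1$, let $0<\eta\le1/(10d)$ be fixed, and let $1\le T\le X^{1/(10d)}$. Set
\[
T_1=T+3X^\eta,\qquad Y=X^{\frac12+\eta}T_1^d\ll X^{7/10}.
\]
Fix a smooth $\Omega:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Define
\[
P(s)=\sum_\fn\frac{\lambda_{a,b}(\fn)}{\nm\fn^s}\Omega\Big(\frac{\nm\fn}{X^{1/4}}\Big),\qquad
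G(s)=\sum_\fn\frac{\mu_{a,b}(\fn)}{\nm\fn^s}\Omega\Big(\frac{\nm\fn}{2Y}\Big).
\]
Call $E$ \emph{regular} if $|P(s)|\le X^\eta$ and $|G(s)|\le X^\eta$ throughout the rectangle $\sigma_0\le\Re s\le3$, $|\Im s|\le T_1$. The next two propositions show that most curves are regular and that regular curves have no zeros much to the right of $\sigma_0$.

\begin{proposition}\label{irregular}
There is $C=C(K)\ge2d$ such that the number of modular $E\in\cE(X)$ which are not regular is $O_\eta\big(T^CX^{\frac56-\frac14(\sigma_0-\frac12)+C\eta}\big)$.
\end{proposition}

\begin{proof}
Using $W(x)=\Omega(x)-\Omega(2x)$, split $P$ and $G$ into $O(\log X)$ pieces with weights $W(\nm\fn/N)$. The pieces with $N\le X^\eta$ contribute $O(X^{2\eta/3})$ in all. So if $E$ is not regular, some piece $B(s)$ with $N>X^\eta$ has modulus at least $1$ at some point of the rectangle.

If $N>X^{1/8}$, put $k=1$. Otherwise choose an integer $k\le1/\eta$ with $X^{1/8}<N^k\le X^{1/4}$. By subharmonicity,
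\[
1\ll(\log X)^2\iint|B(\sigma+it)|^{2k}\,d\sigma\,dt,
\]
where the integral is over the rectangle enlarged by $1/\log X$ on each side. Now sum over $(a,b)\in\cB(c_KX)$. If $N\le X^{1/4}$ we use Lemma \ref{short}. If $N>X^{1/4}$, then $B$ is a piece of $G$, and we use Theorem \ref{mean} with the weight $x^{1/2-\sigma}W(x)$. In either case
\[
\sum_{(a,b)}|B(\sigma+it)|^{2k}\ll T_1^{C_0}Y^{\frac53+\eta}N^{-k(2\sigma-1)}\ll T_1^{C_0}Y^{\frac53+\eta}X^{-\frac14(\sigma_0-\frac12)}.
\]
Integrating, and summing over the pieces, gives the result.
\end{proof}

\begin{proposition}\label{regular}
If $E$ is modular and regular, then
\[
X^{-\eta}\ll|L(s,E)|\ll X^{7\eta}\qquad\text{for }\Re s\ge\sigma_0+50\eta,\ |\Im s|\le T.
\]
\end{proposition}

\begin{proof}
We may assume $\Re s\le2$. The coefficients of $G$ agree with those of $1/L_1$ up to norm $Y$. The series $1-PG$ has no terms of norm at most $X^{1/4}/2$, so $(1-PG)^3$ has none of norm at most $Y$. Since
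\[
G\cdot(3P-3P^2G+P^3G^2)=1-(1-PG)^3,
\]
the series $U=L_0\cdot(3P-3P^2G+P^3G^2)$ has the same coefficients as $L(s,E)$ up to norm $Y$. In the rectangle, $U(s)\ll X^{5\eta}$.

Let $L_Y(s)$ be the Dirichlet series of $L(s,E)$ with the weight $\Omega(\nm\fn/Y)$ inserted. Then
\[
L_Y(s)=\frac1{2\pi i}\int_{(1/\log X)}U(s+z)\widetilde\Omega(z)Y^z\,dz,
\]
where the Mellin transform satisfies $\widetilde\Omega(z)\ll_B|z|^{-1}(1+|z|)^{-B}$. The range $|\Im z|>X^\eta$ is negligible, so
\begin{equation}\label{LY}
L_Y(s)\ll X^{6\eta}\qquad\text{for }\sigma_0\le\Re s\le\tfrac52,\ |\Im s|\le T+2X^\eta.
\end{equation}

Now let $\sigma_0\le\Re s\le2$ and $|\Im s|\le T+X^\eta$. The functional equation gives $L(s,E)=I(s)\pm I(1-s)$, where
\[
I(s')=\frac1{2\pi i}\int_{(3)}L(s'+z,E)\frac{\Gamma_E(s'+z)}{\Gamma_E(s)}e^{z^2}\frac{dz}z .
\]
For $s'\in\{s,1-s\}$ and bounded $\Re(s'+z-s)\ge0$, Stirling's formula bounds the ratio of gamma factors by $(X^{1/2}T_1^d)^{\Re(s'+z-s)}e^{O(1+|z|)}$. Moving the line far to the right shows that $L$ may be replaced by $L_Y$ with a negligible error. We then move it to $\Re(s'+z)=\Re s+1/\log X$. Here $\Re z\geq1/\log X$, so no pole is crossed. By (\ref{LY}) we obtain $L(s,E)\ll X^{7\eta}$, which includes the upper bound.

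For the lower bound consider the entire function $F=L_1G-1$. We have just shown that $F(s)\ll X^{8\eta}$ when $\Re s=\sigma_0$ and $|\Im s|\le T+X^\eta$. On $\Re s=2$ we have $F(s)\ll X^{-1/4}$, since $F$ has no terms of norm at most $Y$. Let $\sigma_0+50\eta\le\Re s_0\le2$ and $|\Im s_0|\le T$. The three lines theorem, applied to $F(s)e^{(s-s_0)^2}$, gives
\[
F(s_0)\ll X^{8\eta-\frac14\cdot\frac{50\eta}{2-\sigma_0}}\le X^{-\eta/3}.
\]
Thus $|L_1(s_0)G(s_0)|\ge\frac12$, and $|L(s_0,E)|\gg X^{-\eta}$.
\end{proof}

\subsection{Proofs of Theorem \ref{density} and Corollary \ref{cor}}
Choose $\eta\le\min(1/(10d),\eps/(C+13))$. The theorem is trivial if $T>X^{1/(10d)}$ or $\sigma<\frac12+50\eta$, since it then allows $\gg X^{5/6}$ exceptions. Otherwise it follows from Propositions \ref{irregular} and \ref{regular} with $\sigma_0=\sigma-50\eta$.

Now let $K$ be totally real. By Freitas, Le Hung and Siksek \cite[Theorem 5]{FLS}, the elliptic curves over $K$ which are not modular have only finitely many $j$-invariants. Curves with $j=0$ or $1728$ have complex multiplication and are modular. Any other value of $j$, together with $a$, determines $b$ up to sign. So only $O(X^{1/3})$ curves in $\cE(X)$ are not modular.

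Apply Theorem \ref{density} with $\sigma=\frac12+\frac\delta2$, $T=X^{\delta/(50C)}$ and $\eps=\delta/200$. There are $O(X^{5/6-\delta/10})$ exceptions, and the other curves satisfy (1) by the functional equation. For these curves the harmonic function $\log|L(s,E)|$ is $O(\log X)$ in the region of the theorem. Hence $L'/L(s,E)\ll_\delta\log X$ for $\Re s\ge\frac12+\delta$ and $|\Im s|\le T-1$.

Up to $O(x^{1/2+\delta})$ from higher prime powers, the sum in (2) is
\[
-\frac1{2\pi i}\int_{(2)}\frac{L'}L(s,E)\widetilde W(s)x^s\,ds.
\]
Move the part with $|\Im s|\le T-1$ to $\Re s=\frac12+\delta$. The rest of the contour is negligible, because $\widetilde W$ decays rapidly and $x\le X^B$. This gives (2). \qed

\subsection{Proof of Theorem \ref{rank}}
Fix $0<\eps<\frac1{10}$. Let $0\le\delta\le1$, and suppose that
\begin{equation}\label{hyp}
X^{-\eps^2}\le|L(s,E)|\le X^{\eps^2}\qquad\text{for }\Re s\ge\tfrac12+\delta,\ |\Im s|\le\log X.
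\end{equation}
Put $\delta_1=\delta+\eps$ and $F(z)=\Lambda(\frac12+z)e^{z^2}$. By (\ref{hyp}) and the functional equation, $F(z)\ll N_E^{1/4+\delta_1/2}X^{\eps^2}$ on the lines $\Re z=\pm\delta_1$; for $|\Im z|>\log X$ this follows from the decay of $e^{z^2}$.

The function $\tan(\pi z/(4\delta_1))$ maps the strip between these lines conformally onto the unit disc and vanishes at $0$. Dividing $F$ by its $r_E$-th power and applying the maximum principle, we get
\[
N_E^{\frac14+\frac\delta2}X^{-\eps^2}\ll|F(\delta)|\ll N_E^{\frac14+\frac{\delta_1}2}X^{\eps^2}\tan\Big(\frac\pi4-\frac{\pi\eps}{4\delta_1}\Big)^{r_E}.
\]
Since $\tan(\frac\pi4-x)\le e^{-2x}$ for $0\le x\le\frac\pi4$, it follows that for large $X$
\begin{equation}\label{rankbound}
\pi r_E\le\delta_1(1+4\eps)\log X+O_\eps(1)\le(\delta+10\eps)\log X.
\end{equation}

By the Euler product, (\ref{hyp}) holds for every curve when $\delta=\frac12+\eps$. So we may assume $\pi R\le(\frac12+11\eps)\log X$. Put $\delta=\pi R/\log X-11\eps\le\frac12$. If $\delta\ge0$, then by (\ref{rankbound}) every curve with $r_E\ge R$ violates (\ref{hyp}). By Theorem \ref{density}, the number of these curves is
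\[
\ll(\log X)^CX^{\frac56-\frac\delta4+\eps^2}\ll X^{\frac56+3\eps}e^{-\pi R/4}.
\]
If $\delta<0$, this bound is trivial. This proves the first assertion.

For fixed $\kappa>0$, it shows that only $o(X^{5/6})$ modular curves in $\cE(X)$ have $r_E\ge\kappa\log X$. All of them have $r_E\ll\log X$, and the second assertion follows. \qed

\end{document}
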